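\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\cN}{\mathcal{N}}

\title[Unconditional well-posedness for ZK in $L^2$]{Unconditional well-posedness of the Zakharov--Kuznetsov equation in $L^2(\R^2)$ and $L^2(\R^3)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Zakharov--Kuznetsov equation; unconditional uniqueness in $L^2$}
\subjclass[2020]{35Q53; 35A02}

\begin{document}

\begin{abstract}
We prove that, in dimensions two and three, a distributional solution of the Zakharov--Kuznetsov equation
$$\pa_t u+\pa_{x_1}\Delta u+\pa_{x_1}(u^2)=0$$
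that is bounded in $L^2(\R^d)$ is determined by its initial value. The equation is therefore unconditionally globally well-posed in $L^2(\R^d)$, the largest space of the Sobolev scale on which the nonlinearity is defined. The proof rests on refined Strichartz estimates on frequency dependent time intervals and on an induction on the length of these intervals. In dimension three it also uses the almost orthogonality of the Duhamel increments of a weak solution.
\end{abstract}

\maketitle

\section{Introduction}
This paper is concerned with the uniqueness of weak solutions to the Zakharov--Kuznetsov (ZK) equation
\begin{equation}\label{ZK}
\begin{cases}
\pa_t u+\pa_1\Delta u+\pa_1(u^2)=0,\quad (t,x)\in\R\times\R^d,\\
u(0,x)=u_0(x),
\end{cases}
\end{equation}
where $d\in\{2,3\}$, $u$ is real-valued and $\pa_1=\pa_{x_1}$. This equation was introduced in \cite{ZK74} as a model for ion-acoustic waves in a magnetized plasma. For $d=1$ it reduces to the Korteweg--de Vries (KdV) equation.

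By a \emph{weak solution} on $[0,T]$ we mean a function $u\in L^\infty(]0,T[;L^2(\R^d))$ that satisfies the equation in the sense of distributions. Since $\pa_t u\in L^\infty(]0,T[;H^{-3})$, such a function has a representative that is weakly continuous from $[0,T]$ into $L^2$. This gives a meaning to the initial condition. We ask whether a weak solution is unique when no auxiliary norm, local smoothing property or conservation law is assumed. The square of an element of $H^s$ is in general undefined for $s<0$, so $L^2$ is the endpoint of the Sobolev scale for this question.

Uniqueness statements of this kind are called unconditional, after Kato \cite{Kato95}. For KdV, unconditional uniqueness in $L^2$ is due to Zhou \cite{Zhou} on the line and to Babin, Ilyin and Titi \cite{BIT11} on the circle. Molinet and Zhu \cite{MZ} recently proved it on the line for fractional KdV equations with dispersion $D_x^\alpha\pa_x$, $\frac{55}{38}<\alpha\le2$. Another recent endpoint result, in which the nonlinearity is also merely integrable, is that of Luo and Zheng \cite{LZ} on the cubic Schr\"odinger equation in $\dot H^{1/2}(\R^3)$.

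The Cauchy problem \eqref{ZK} has a long history. In the plane, Faminskii \cite{Fa95} proved global well-posedness in $H^1$. The local theory was extended to $s>\frac34$ in \cite{LP09} and to $s>\frac12$ in \cite{GH14,MP15}. In $\R^3$, local well-posedness was obtained for $s>\frac98$ in \cite{LS09} and for $s>1$ in \cite{RV12}. Kinoshita \cite{Ki21} then reached $s>-\frac14$ for $d=2$, and Herr and Kinoshita \cite{HK23} reached $s>-\frac12$ for $d=3$. These two works give global well-posedness in $L^2(\R^d)$, with uniqueness in a Bourgain space. As far as we know, uniqueness for \eqref{ZK} without an auxiliary space has only been available at positive regularity. Our main result removes this restriction.

\begin{theo}\label{th1}
Let $d\in\{2,3\}$. Then \eqref{ZK} is unconditionally globally well-posed in $L^2(\R^d)$. More precisely, for any $u_0\in L^2(\R^d)$ and any $T>0$, \eqref{ZK} has exactly one weak solution on $[0,T]$. It is the restriction of a global solution $u\in C(\R;L^2(\R^d))$, which conserves the $L^2$-norm and depends continuously on $u_0$.
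\end{theo}

\begin{rema}
Existence and continuous dependence are taken from \cite{Ki21,HK23}. What we prove is that there is no other weak solution. In particular, uniqueness holds in $L^\infty(]0,T[;H^s(\R^d))$ for every $s\ge0$. Moreover, every weak solution is strongly continuous in $L^2$ and conserves the $L^2$-norm, however it was constructed.
\end{rema}

Let us describe the proof. The starting point is the key idea of \cite{MZ}, which builds on \cite{KT03,IKT08,MT}. One writes the Duhamel formula for the frequency $N$ on time intervals whose length depends on $N$, and one measures $u^2$ in $L^\infty_tL^1_x$ by means of a dual Strichartz estimate. Bilinear estimates for free waves then become available for a weak solution. They are used to place the solution in a Bourgain space of negative regularity, where differences are estimated.

For ZK the first step shows that $P_Nu$ behaves like a free wave on intervals of length $N^{-\beta}$, with $\beta\approx\frac32$ if $d=2$ and $\beta\approx2$ if $d=3$. This is far from sufficient. We therefore iterate: if the property holds with the exponent $\beta$ at all frequencies, then it holds with $\beta-\frac1{500}$. After finitely many steps $u$ belongs to a space in which the estimates of \cite{Ki21,HK23} give uniqueness. Unlike in \cite{MZ}, no energy estimate is needed.

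The difficulty lies in the interaction of two waves of frequency $K$ that produce a frequency $N\ll K$, since the high frequencies are only controlled on much shorter intervals. For $d=2$, the transversality estimate of Molinet and Pilod \cite{MP15} is enough to handle it. For $d=3$ there are two further obstructions.

The first occurs at $\beta=2$. A wave of frequency $K$ travels a unit distance in time $K^{-2}$, so transversality gives no decay in $K$. We get past this by showing that the Duhamel increments of $P_Ku$ over disjoint intervals are almost orthogonal. Their sum is bounded in $L^2$, so most of them are small (Lemma \ref{incr}). This argument is a relative of the double Duhamel trick of \cite{CKSTT08}.

The second occurs at $\beta=\frac32$ and $K=N^2$, where transversality and the estimate of \cite{HK23} both give exactly no gain. Here we prove a convolution estimate that uses the curvature of the level sets of the dispersion relation together with the derivative $\pa_1$ (Lemma \ref{conv}). It is in the spirit of the nonlinear Loomis--Whitney inequalities of \cite{BHT10}.

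\medskip
\noindent{\bf Plan of the paper:} Section \ref{S2} fixes the notation and collects the linear estimates and the results that we quote. The refined estimates on short time intervals are established in Section \ref{S3}. In Section \ref{S4} we run the induction and show that weak solutions lie in a Bourgain space. Section \ref{S5} treats the difference of two solutions, and Theorem \ref{th1} is proved in Section \ref{S6}. The Appendix contains the proof of the convolution estimate and a remark on the exponents in the quoted bilinear estimate.

\section{Notation, function spaces and basic estimates}\label{S2}

\subsection{Notation}
We write $A\lesssim B$ if $A\le CB$, and $A\sim B$ if $A\lesssim B\lesssim A$. The notation $K\gg N$ means that $K\ge C_0N$ for a sufficiently large absolute constant $C_0$. We set $a_+=\max(a,0)$. For $\xi=(\xi_1,\xi')\in\R\times\R^{d-1}$, let
$$\om(\xi)=\xi_1|\xi|^2,\qquad U(t)=e^{-t\pa_1\Delta}=e^{it\om(D)}.$$

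The letters $K,M,N$ denote dyadic numbers $\ge1$. Fix a smooth radial function $\eta$ with $0\le\eta\le1$, equal to $1$ for $|\xi|\le1$ and to $0$ for $|\xi|\ge2$. We set $P_{\le N}=\eta(D/N)$, $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for $N\ge2$, and $u_N=P_Nu$. The symbol of $P_N$ is supported in $A_N$, where
$$A_1=\{|\xi|\le2\},\qquad A_N=\{N/2\le|\xi|\le2N\}\quad(N\ge2).$$
A function \emph{has frequencies in} $A$ if its spatial Fourier transform is supported in $A$. For a time interval $J$ we put
$$\Lambda_J(v_1,v_2,v_3)=\int_J\int_{\R^d}v_1v_2v_3\,dx\,dt .$$

\subsection{Function spaces}
The Bourgain space $X^{s,b}$ is defined by the norm
$$\|v\|_{X^{s,b}}=\big\|\langle\xi\rangle^s\langle\tau-\om(\xi)\rangle^b\,\widehat v(\tau,\xi)\big\|_{L^2_{\tau,\xi}},$$
and $X^{s,b}_I$ is the space of restrictions to $I\times\R^d$, with the quotient norm. Since $\om$ is odd, complex conjugation is an isometry of $X^{s,b}$. When a function on $I\times\R^d$ has frequencies in $A$, we always choose extensions with frequencies in $A$.

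\subsection{Preliminary lemmas}
The following facts are standard, see \cite[Section 2.6]{Tao06}.

\begin{lemm}\label{lin}
Let $\frac12<b<1$, $s\in\R$, and let $I$ be an interval with $|I|\le1$ and $t_0\in I$. The constants below do not depend on $I$.
\begin{enumerate}
\item[(a)] $X^{s,b}_I\hookrightarrow C(I;H^s)$, and
$$\Big\|U(t-t_0)f+\int_{t_0}^tU(t-t')g(t')\,dt'\Big\|_{X^{s,b}_I}\lesssim\|f\|_{H^s}+\|1_Ig\|_{X^{s,b-1}}.$$
\item[(b)] If $-\frac12<c\le c'<\frac12$, then $\|1_Ig\|_{X^{s,c}}\lesssim|I|^{c'-c}\|g\|_{X^{s,c'}}$.
\item[(c)] Any $v\in X^{0,b}$ with frequencies in $A$ can be written as $v(t)=\int_\R e^{i\lambda t}U(t)f_\lambda\,d\lambda$, where $f_\lambda$ has frequencies in $A$ and $\int_\R\|f_\lambda\|_{L^2}\,d\lambda\lesssim\|v\|_{X^{0,b}}$.
\end{enumerate}
\end{lemm}

We will use the bilinear estimates that underlie the local theory. Set
$$s_2=-\tfrac14,\qquad s_3=-\tfrac12 .$$

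\begin{theo}[\cite{Ki21} for $d=2$, \cite{HK23} for $d=3$]\label{KHK}
For any $s>s_d$ there exist $b=\frac12+$ and $b'\in\,]b-1,0[$ such that
\begin{equation}\label{BB}
\|\pa_1(vw)\|_{X^{s,b'}}\lesssim\|v\|_{X^{s,b}}\|w\|_{X^{s,b}} .
\end{equation}
\end{theo}

In \cite{Ki21} the estimate is written after the linear change of variables of \cite{GH14}. The notation $b=\frac12+$ means that $b>\frac12$ may be taken as close to $\frac12$ as we wish, which is what the proofs in these papers give. For $d=3$ one only needs to know that \eqref{BB} holds for some $b\in\,]\frac12,1[$. Indeed, Lemma \ref{bclose} shows that $b$ then tends to $\frac12$ as $s$ tends to $s_3$.

We fix once and for all $\kappa=10^{-4}$ and exponents $s,b,b'$ for which \eqref{BB} holds, with
\begin{equation}\label{param}
s_d<s<s_d+\kappa,\qquad \tfrac12<b<\tfrac12+\kappa,\qquad b-1<b'<0 .
\end{equation}
If $v_j$ has frequencies in $A_{N_j}$ and $|J|\le1$, then \eqref{BB}, duality and Lemma \ref{lin}(b) give
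\begin{equation}\label{T}
|\Lambda_J(v_1,v_2,\pa_1v_3)|\lesssim N_1^sN_2^sN_3^{-s}\prod_{j=1}^3\|v_j\|_{X^{0,b}_J}.
\end{equation}

\subsection{Strichartz estimates}
The next estimates are essentially contained in \cite{Fa95,LS09}. We include the short proof.

\begin{lemm}\label{str}
If $d=2$, then
\begin{equation}\label{str2}
\|U(t)f\|_{L^3_tL^\infty_x}\lesssim\|f\|_{L^2}.
\end{equation}
If $d=3$ and $f$ has frequencies in $\{|\xi|\lesssim K\}$, then
\begin{align}
\|\pa_1^2U(t)f\|_{L^\infty_x}&\lesssim\min\big(K^5,K|t|^{-4/3}\big)\|f\|_{L^1},\label{disp}\\
\|\pa_1U(t)f\|_{L^2_tL^\infty_x}&\lesssim K\|f\|_{L^2}.\label{str3}
\end{align}
\end{lemm}

\begin{proof}
For $d=2$ we have $2\om(\xi)=(\xi_1+\xi_2/\sqrt3)^3+(\xi_1-\xi_2/\sqrt3)^3$. The kernel of $U(t)$ is thus a product of two Airy kernels, and it is $O(|t|^{-2/3})$. The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality give \eqref{str2}.

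Let $d=3$. The bound $K^5$ is Bernstein's inequality. Choose $\chi\in C_0^\infty(\R)$ such that $\chi(D_1/K)f=f$. Computing the Fresnel integral in $\xi'$, we find that the kernel of $\pa_1^2\chi(D_1/K)U(t)$ is
$$\frac ct\int_\R\xi_1\,\chi(\xi_1/K)\,e^{i\Phi(\xi_1)}\,d\xi_1,\qquad
\Phi(\xi_1)=x_1\xi_1+t\xi_1^3-\frac{|x'|^2}{4t\xi_1}.$$
On each half-line,
$$|\Phi'''(\xi_1)|=\Big|6t+\frac{3|x'|^2}{2t\xi_1^4}\Big|\ge6|t| .$$
By van der Corput's lemma the kernel is $O(K|t|^{-4/3})$, which proves \eqref{disp}. The function $\min(K^5,K|t|^{-4/3})$ has integral $O(K^2)$. Hence \eqref{str3} follows from the $TT^*$ argument and Young's inequality.
\end{proof}

\section{Refined linear and bilinear estimates}\label{S3}
In this section and the next one, $0<T\le1$ and $u$ is a weak solution on $[0,T]$ with $\|u\|_{L^\infty_TL^2_x}\le R$. Implicit constants may depend on $R$, but not otherwise on $u$ or $T$. The intervals on which $u$ is considered are contained in $[0,T]$. For every $N$ and all $t_0,t\in[0,T]$,
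\begin{equation}\label{duh}
u_N(t)=U(t-t_0)u_N(t_0)-\int_{t_0}^tU(t-t')\pa_1P_N(u^2)(t')\,dt' .
\end{equation}

A \emph{test function of frequency $N$} is a function $\varphi$ with frequencies in $A_N$ and $\|\varphi\|_{X^{0,b}}\le1$. We set
$$\cN_N(I)=\sup\big\{|\Lambda_I(u,u,\pa_1\varphi)|\ :\ \varphi\text{ is a test function of frequency }N\big\}.$$
This quantity is subadditive with respect to $I$.

\begin{defi}
Let $\beta>0$. We say that $(H_\beta)$ holds if
$$\|u_N\|_{X^{0,b}_I}\lesssim1\quad\text{for all $N$ and all intervals $I$ with }|I|\le N^{-\beta}.$$
\end{defi}
Note that $(H_\beta)$ implies $(H_{\beta'})$ for $\beta'\ge\beta$.

\subsection{Refined linear estimates}

\begin{lemm}\label{start}
For all $N$ and $I$,
\begin{equation}\label{XN}
\|u_N\|_{X^{0,b}_I}\lesssim1+N^{20\kappa}\cN_N(I),
\end{equation}
and
\begin{equation}\label{L1}
\cN_N(I)\lesssim N|I|^{2/3}\quad(d=2),\qquad\cN_N(I)\lesssim N|I|^{1/2}\quad(d=3).
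\end{equation}
In particular, $(H_{8/5})$ holds if $d=2$ and $(H_{2.01})$ holds if $d=3$.
\end{lemm}

\begin{proof}
By \eqref{duh} and Lemma \ref{lin}(a), to prove \eqref{XN} we have to estimate $g=1_I\pa_1P_N(u^2)$ in $X^{0,b-1}$. Bernstein's inequality gives $\|g\|_{L^2_{t,x}}\lesssim N^{5/2}$. The region $|\tau-\om(\xi)|>N^{10}$ therefore contributes $O(N^{10(b-1)+5/2})=O(1)$.

For the rest we argue by duality. Let $\|\psi\|_{X^{0,1-b}}\le1$, with $\widehat\psi$ supported in $|\tau-\om(\xi)|\le N^{10}$. Then $P_N\psi$ has frequencies in $A_N$ and $\|P_N\psi\|_{X^{0,b}}\lesssim N^{10(2b-1)}\le N^{20\kappa}$. Thus $|\iint g\psi|\lesssim N^{20\kappa}\cN_N(I)$, and \eqref{XN} follows.

By Lemmas \ref{str} and \ref{lin}(c), a test function of frequency $N$ satisfies
\begin{equation}\label{test}
\|\pa_1\varphi\|_{L^3_tL^\infty_x}\lesssim N\quad(d=2),\qquad\|\pa_1\varphi\|_{L^2_tL^\infty_x}\lesssim N\quad(d=3).
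\end{equation}
Since $\|u^2\|_{L^\infty_TL^1_x}\le R^2$, H\"older's inequality gives \eqref{L1}. The last assertion follows because $\frac32+30\kappa\le\frac85$ and $2+40\kappa\le2.01$.
\end{proof}

In dimension three, \eqref{str3} shows that $u_K$ is close to a free wave on intervals much shorter than $K^{-2}$. The next lemma shows that, on average, this remains true on intervals much shorter than $K^{-3/2}$.

\begin{lemm}\label{incr}
Let $d=3$ and $h>0$. If $t_0\le t_1\le\dots\le t_n$ are points of $[0,T]$ with $t_{j+1}-t_j\le h$, then
\begin{equation}\label{orth}
\sum_{j=0}^{n-1}\big\|u_K(t_{j+1})-U(t_{j+1}-t_j)u_K(t_j)\big\|_{L^2}^2\lesssim1+nKh^{2/3}.
\end{equation}
Assume in addition that the points $t_j$ are equally spaced. Let $I=[t_0,t_n]$ and define $u_K^\flat(t)=U(t-t_j)u_K(t_j)$ for $t\in[t_j,t_{j+1}[$. Then
\begin{equation}\label{approx}
\|u_K-u_K^\flat\|_{L^2_IL^2_x}^2\lesssim h\big(1+nKh^{2/3}\big).
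\end{equation}
\end{lemm}

\begin{proof}
By \eqref{duh},
$$D_j:=U(-t_{j+1})u_K(t_{j+1})-U(-t_j)u_K(t_j)=-\int_{t_j}^{t_{j+1}}U(-t)\pa_1P_K(u^2)(t)\,dt .$$
The left-hand side of \eqref{orth} equals $\sum_j\|D_j\|_{L^2}^2$. The sum of the $D_j$ telescopes, so $\|\sum_jD_j\|_{L^2}\le2R$. By \eqref{disp}, for $t\ne t'$,
$$\big|\big\langle U(-t)\pa_1P_K(u^2)(t),\,U(-t')\pa_1P_K(u^2)(t')\big\rangle\big|\lesssim K|t-t'|^{-4/3}R^4 .$$
Hence, for each $j$,
$$\sum_{k>j}|\langle D_j,D_k\rangle|\lesssim K\int_{t_j}^{t_{j+1}}\int_{t_{j+1}}^\infty(t'-t)^{-4/3}\,dt'\,dt\lesssim Kh^{2/3}.$$
Now \eqref{orth} follows from
$$\sum_j\|D_j\|_{L^2}^2\le\Big\|\sum_jD_j\Big\|_{L^2}^2+2\sum_{j<k}|\langle D_j,D_k\rangle| .$$

For $0\le r\le t_1-t_0$, apply \eqref{orth} to the points $t_0,\,t_0+r,\,t_1,\,t_1+r,\dots,t_n$. This gives
$$\sum_{j=0}^{n-1}\|(u_K-u_K^\flat)(t_j+r)\|_{L^2}^2\lesssim1+nKh^{2/3}$$
for $r<t_1-t_0$. Integrating in $r$ yields \eqref{approx}.
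\end{proof}

\subsection{Refined bilinear estimates}
We state the bilinear estimates in dual form. The resonance function is
$$\Omega(\xi,\mu)=\om(\xi+\mu)-\om(\xi)-\om(\mu).$$
The following lemma is proved in the Appendix. Its first part is the transversality estimate of \cite{MP15}.

\begin{lemm}\label{conv}
Let $K\gg N$, $L>0$ and $\lambda\in\R$. Let $f_1,f_2,f_3\ge0$ have norm one in $L^2(\R^d)$, with $f_1,f_2$ supported in $\{|\xi|\sim K\}$ and $f_3$ supported in $\{|\mu|\le2N\}$. Set $\Sigma=\{(\xi,\mu):|\Omega(\xi,\mu)-\lambda|\le L\}$. Then
\begin{equation}\label{conv1}
\iint_\Sigma f_1(\xi)f_2(\xi+\mu)f_3(\mu)\,d\xi\,d\mu\lesssim N^{\frac{d-1}2}K^{-1}L^{\frac12}.
\end{equation}
If moreover $d=3$ and $L\ge N^3$, then
\begin{equation}\label{conv2}
\iint_\Sigma|\mu_1|\,f_1(\xi)f_2(\xi+\mu)f_3(\mu)\,d\xi\,d\mu\lesssim N^2K^{-1}L^{\frac12}\Big(\frac L{KN^2}\Big)^{\frac14}.
\end{equation}
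\end{lemm}

\begin{prop}\label{short}
Let $K\gg N$, $L\ge1$ and $|J|\le L^{-1}$. Let $v_1,v_2$ have frequencies in $\{|\xi|\sim K\}$, let $v_3$ have frequencies in $\{|\xi|\le2N\}$, and assume that $\|v_j\|_{X^{0,b}_J}\le1$. Then
\begin{equation}\label{short1}
|\Lambda_J(v_1,v_2,v_3)|\lesssim N^{\frac{d-1}2}K^{-1}L^{-\frac12}\log K .
\end{equation}
If moreover $d=3$ and $L\ge N^3$, then
\begin{equation}\label{short2}
|\Lambda_J(v_1,v_2,\pa_1v_3)|\lesssim N^2K^{-1}L^{-\frac12}\Big(\frac L{KN^2}\Big)^{\frac14}\log K .
\end{equation}
\end{prop}

\begin{proof}
By Lemma \ref{lin}(c) we may assume that $v_j=e^{i\lambda_jt}U(t)g_j$ with $\|g_j\|_{L^2}=1$. Let $\lambda=\lambda_1+\lambda_2+\lambda_3$. By Plancherel's theorem,
$$\Lambda_J(v_1,v_2,v_3)=c\iint\Big(\int_Je^{it(\lambda-\Omega(\xi,\mu))}\,dt\Big)\widehat g_1(\xi)\,\widehat g_2(-\xi-\mu)\,\widehat g_3(\mu)\,d\xi\,d\mu .$$
On the set where $\Omega-\lambda\in[kL,(k+1)L[$, $k\in\Z$, the time integral is $O(L^{-1}(1+|k|)^{-1})$. Since $|\Omega|\lesssim K^3$ and $L\ge1$, only $O(K^3)$ values of $k$ occur. The sum of $(1+|k|)^{-1}$ over these values is $O(\log K)$. Applying \eqref{conv1} for each $k$ gives \eqref{short1}. In the same way, \eqref{conv2} gives \eqref{short2}.
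\end{proof}

We now apply these estimates to the high-high interactions of the solution. For $K\ge64N$, let
$$\cN_{N,K}(I)=\sup|\Lambda_I(u_K,u_M,\pa_1\varphi)|,$$
where the supremum is taken over $M\in\{K/4,K/2,K\}$ and over the test functions $\varphi$ of frequency $N$.

\begin{prop}\label{hh}
Assume $(H_\beta)$, and let $K\ge64N$ and $|I|\le N^{-\beta}$. Then
\begin{equation}\label{hh1}
\cN_{N,K}(I)\lesssim N^s(K/N)^{\beta+2s}.
\end{equation}
If $K\gg N$ and $L\ge K^\beta$, then
\begin{equation}\label{hh2}
\cN_{N,K}(I)\lesssim N^{\frac{d+1}2-\beta}K^{-1}L^{\frac12}\log K .
\end{equation}
If $d=3$, $K\gg N$ and $L\ge\max(K^\beta,N^3)$, then
\begin{equation}\label{hh3}
\cN_{N,K}(I)\lesssim N^{\frac32-\beta}K^{-\frac54}L^{\frac34}\log K .
\end{equation}
\end{prop}

\begin{proof}
Let $L\ge K^\beta$. Split $I$ into $O(LN^{-\beta})$ intervals $J$ of length at most $L^{-1}$. By $(H_\beta)$, $u_K$ and $u_M$ are bounded in $X^{0,b}_J$ for each of them. Taking $L=K^\beta$ and summing \eqref{T} over $J$ gives \eqref{hh1}. Summing \eqref{short1}, with $\|\pa_1\varphi\|_{X^{0,b}}\lesssim N$, gives \eqref{hh2}. Summing \eqref{short2} gives \eqref{hh3}.
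\end{proof}

None of these bounds decays in $K$ when $\beta\ge2$. The next one does, and it does not require $(H_\beta)$.

\begin{prop}\label{tail}
Let $d=3$, $1.9\le\beta\le2.01$ and $|I|\le N^{-\beta}$. If $K\gg N$ and $K\ge N^{7/5}$, then
$$\cN_{N,K}(I)\lesssim K^{-1/25}.$$
\end{prop}

\begin{proof}
Let $h=K^{-7/4}$, so that $h\le N^{-\beta}$. Split $I$ into $n=\lceil N^{-\beta}/h\rceil$ intervals of equal length, and define $u_K^\flat$ and $u_M^\flat$ as in Lemma \ref{incr}. On each of these intervals, $u_K^\flat$ and $u_M^\flat$ are free waves with $L^2$-norm at most $R$. By \eqref{short1} with $L=h^{-1}$,
$$|\Lambda_I(u_K^\flat,u_M^\flat,\pa_1\varphi)|\lesssim nN^2K^{-1}h^{1/2}\log K\lesssim N^{2-\beta}K^{-1/8}\log K .$$
On the other hand, by \eqref{test} and \eqref{approx},
\begin{align*}
|\Lambda_I(u_K,u_M,\pa_1\varphi)-\Lambda_I(u_K^\flat,u_M^\flat,\pa_1\varphi)|
&\lesssim N\,\|u_Ku_M-u_K^\flat u_M^\flat\|_{L^2_IL^1_x}\\
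&\lesssim N\big(h+N^{-\beta}Kh^{2/3}\big)^{1/2}\\
&\lesssim NK^{-7/8}+N^{1-\beta/2}K^{-1/12}.
\end{align*}
Since $N\le K^{5/7}$ and $2-\beta\le\frac1{10}$, the three terms obtained are bounded by $K^{-3/56}\log K$, $K^{-9/56}$ and $K^{-1/21}$ respectively.
\end{proof}

\section{A priori estimates on weak solutions to \eqref{ZK}}\label{S4}
Let $\beta_2=\frac85$ and $\beta_3=2.01$, so that $(H_{\beta_d})$ holds by Lemma \ref{start}. The following proposition is the induction step.

\begin{prop}\label{gain}
Let $\frac18\le\beta\le\beta_d$ and assume $(H_\beta)$. Then
\begin{equation}\label{eqgain}
\cN_N(I)\lesssim N^{-1/250}\quad\text{for all $N$ and all }|I|\le N^{-\beta}.
\end{equation}
\end{prop}

\begin{proof}
By \eqref{L1} we may assume that $N$ is large. Let $\varphi$ be a test function of frequency $N$. By dominated convergence, $\Lambda_I(u,u,\pa_1\varphi)$ is the limit of $\Lambda_I(P_{\le K}u,P_{\le K}u,\pa_1\varphi)$ as $K\to\infty$. It thus suffices to bound
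$$\sum_{M\le K}|\Lambda_I(u_K,u_M,\pa_1\varphi)| .$$
By frequency localization, a term of this sum vanishes unless either $N/8\le K\le32N$, or $K\ge64N$ and $M\ge K/4$.

\smallskip
\noindent\emph{Contribution of $N/8\le K\le32N$.}
After splitting $I$ into $O(1)$ pieces, we may assume by $(H_\beta)$ that $u_K$ and $u_M$ are bounded in $X^{0,b}_I$. By \eqref{T} each term is $O(M^s)$. Since $s<-\frac15$, the terms with $M\ge N^{1/32}$ contribute $O(N^{-1/160})$.

For $M<N^{1/32}$ we apply \eqref{short1} with $L=N^\beta$, taking $u_M$ as the low frequency factor and $u_K$, $\pa_1\varphi$ as the high frequency factors. We get
$$|\Lambda_I(u_K,u_M,\pa_1\varphi)|\lesssim N\cdot M^{\frac{d-1}2}N^{-1}N^{-\beta/2}\log N\lesssim MN^{-1/16}\log N .$$
These terms contribute $O(N^{-1/32}\log N)$.

\smallskip
It remains to estimate $\sum_{K\ge64N}\cN_{N,K}(I)$. We write $K=N^p$. In each of the three cases below we choose a threshold $p_0\in[\frac{21}{20},3]$. Since $N$ is large, $p\ge p_0$ implies $K\gg N$. For $p\le p_0$ we use \eqref{hh1} and \eqref{param}, which give
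\begin{equation}\label{eT}
\cN_{N,K}(I)\lesssim N^{e+5\kappa},\qquad e=s_d+(p_0-1)(\beta+2s_d)_+ .
\end{equation}
There are $O(\log N)$ such values of $K$. Their contribution is therefore acceptable as soon as $e\le-\frac3{100}$.

\smallskip
\noindent\emph{Case 1: $d=2$.}
We take $p_0=1+(1-\beta)_++\frac1{20}$. Since $(1-\beta)_+(\beta-\frac12)_+\le\frac1{16}$, we have
$$e\le-\tfrac14+\tfrac1{16}+\tfrac{11}{200}<-\tfrac18 .$$
For $p\ge p_0$ we use \eqref{hh2} with $L=K^\beta$:
$$\cN_{N,K}(I)\lesssim N^{\frac{1-\beta}2}(K/N)^{-(1-\frac\beta2)}\log K .$$
Here $1-\frac\beta2\ge\frac15$, and $(1-\beta)_+(1-\frac\beta2)\ge\frac{1-\beta}2$. Hence the right-hand side is at most $N^{-1/100}(K/N^{p_0})^{-1/5}\log K$. Its sum over $K\ge N^{p_0}$ is $O(N^{-1/100}\log N)$.

\smallskip
\noindent\emph{Case 2: $d=3$ and $1.9\le\beta\le2.01$.}
We take $p_0=\frac75$. Then $e\le-\frac12+\frac25\cdot1.01<-\frac9{100}$. By Proposition \ref{tail}, the frequencies $K\ge N^{7/5}$ contribute $O(N^{-7/125})$.

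\smallskip
\noindent\emph{Case 3: $d=3$ and $\frac18\le\beta\le1.9$.}
We take $p_0=3-\frac45\beta+\frac1{50}$. The maximum of $(2-\frac45\beta)(\beta-1)$ is $\frac9{20}$, so
$$e\le-\tfrac12+\tfrac9{20}+\tfrac1{50}=-\tfrac3{100}.$$
For $p\ge p_0$ we set $L=\max(K^\beta,N^3)$. Note that $p_0<4-\beta$.

Assume first that $p_0\le p\le4-\beta$. By \eqref{hh3},
$$\cN_{N,K}(I)\lesssim N^{\max(e_1,e_2)}\log N,$$
where
$$e_1=\frac{15}4-\beta-\frac{5p}4,\qquad e_2=\frac32-\beta+\frac{p(3\beta-5)}4 .$$
The choice of $p_0$ gives $e_1\le-\frac1{40}$. The exponent $e_2$ is affine in $p$, so it is enough to evaluate it at $p=3-\frac45\beta$ and at $p=4-\beta$. The two values are
$$-\frac94+\frac{9\beta}4-\frac{3\beta^2}5\le-\frac9{64}\qquad\text{and}\qquad-\frac{(2-\beta)(7-3\beta)}4\le-\frac1{40}.$$
This range therefore contributes $O(N^{-1/40}\log^2N)$.

Assume next that $p=4-\beta+q$ with $q\ge0$. By \eqref{hh2}, $\cN_{N,K}(I)\lesssim N^{e_3}\log K$, where
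\begin{align*}
e_3&=\max\Big(\frac72-\beta-p,\ -\frac{(p-2)(2-\beta)}2\Big)\\
&=\max\Big(-\frac12-q,\ -\frac{(2-\beta)^2}2-\frac{q(2-\beta)}2\Big)\le-\frac1{200}-\frac q{20}.
\end{align*}
Thus $\cN_{N,K}(I)\lesssim N^{-1/200}(K/N^{4-\beta})^{-1/20}\log K$. The sum over $K\ge N^{4-\beta}$ is $O(N^{-1/200}\log N)$.

\smallskip
All the contributions are $O(N^{-1/250})$, which completes the proof.
\end{proof}

\begin{prop}\label{apriori}
Let $0<T\le1$ and let $u$ be a weak solution on $[0,T]$ with $\|u\|_{L^\infty_TL^2_x}\le R$. Then $u\in X^{s,b}_{[0,T]}$ and
$$\|u\|_{X^{s,b}_{[0,T]}}\le C(R).$$
\end{prop}

\begin{proof}
Assume $(H_\beta)$ for some $\beta\in[\frac18,\beta_d]$. An interval $I$ of length at most $N^{-\beta+1/500}$ is the union of $O(N^{1/500})$ intervals of length at most $N^{-\beta}$. By Proposition \ref{gain} and subadditivity, $\cN_N(I)\lesssim N^{-1/500}$. Since $20\kappa=\frac1{500}$, \eqref{XN} shows that $(H_{\beta-1/500})$ holds. Starting from $(H_{\beta_d})$, we obtain $(H_{1/8})$ in fewer than $1000$ steps.

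One more application of Proposition \ref{gain} gives $\cN_N([0,T])\lesssim N^{1/8-1/250}$. By \eqref{XN}, $\|u_N\|_{X^{0,b}_{[0,T]}}\lesssim N^{1/8}$. Since $s<-\frac15$,
$$\sum_N\|u_N\|_{X^{s,b}_{[0,T]}}\lesssim\sum_NN^{s+1/8}\lesssim1 .$$
The series $\sum_Nu_N$ therefore converges in $X^{s,b}_{[0,T]}$, and its sum is $u$.
\end{proof}

\section{Estimates on the difference of two solutions to \eqref{ZK}}\label{S5}

\begin{prop}\label{diff}
Let $0<T\le1$ and let $u,v$ be weak solutions on $[0,T]$ whose norms in $L^\infty_TL^2_x$ are at most $R$. Then
$$\sup_{0\le t\le T}\|u(t)-v(t)\|_{H^s}\le C(R)\|u(0)-v(0)\|_{H^s}.$$
\end{prop}

\begin{proof}
Set $w=u-v$ and $z=u+v$, so that
$$\pa_tw+\pa_1\Delta w+\pa_1(zw)=0 .$$
By Proposition \ref{apriori}, $w$ and $z$ belong to $X^{s,b}_{[0,T]}$, with norms at most $C(R)$. Let $I=[t_0,t_1]\subset[0,T]$ and $\varepsilon=b'-b+1>0$. By \eqref{BB} and Lemma \ref{lin}(b),
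$$\|1_I\pa_1(P_{\le N}z\,P_{\le N}w)\|_{X^{s,b-1}}\lesssim|I|^\varepsilon\|z\|_{X^{s,b}_I}\|w\|_{X^{s,b}_I}$$
uniformly in $N$. As $N\to\infty$, $P_{\le N}z\,P_{\le N}w$ converges to the pointwise product $zw$ in $L^1(I\times\R^d)$. The same bound therefore holds for $1_I\pa_1(zw)$. The Duhamel formula and Lemma \ref{lin}(a) then give
$$\|w\|_{X^{s,b}_I}\le C\|w(t_0)\|_{H^s}+C(R)|I|^\varepsilon\|w\|_{X^{s,b}_I}.$$
If $|I|\le\delta$, with $\delta=\delta(R)$ small enough, the last term can be absorbed. We obtain $\sup_I\|w(t)\|_{H^s}\lesssim\|w(t_0)\|_{H^s}$. We conclude by covering $[0,T]$ with at most $1+\delta^{-1}$ consecutive intervals of this kind.
\end{proof}

\section{Unconditional well-posedness in $L^2(\R^d)$}\label{S6}

\subsection{Unconditional uniqueness}
Let $T>0$ and let $u,v$ be two weak solutions on $[0,T]$ with the same initial value. By Proposition \ref{diff} they coincide on $[0,\min(1,T)]$. The equation is invariant under time translations, so finitely many repetitions give $u=v$ on $[0,T]$. Negative times are treated by the symmetry $(t,x)\mapsto(-t,-x)$.

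\subsection{Global existence and continuity with respect to initial data}
By \cite{Ki21} for $d=2$ and \cite{HK23} for $d=3$, every real-valued $u_0\in L^2(\R^d)$ gives rise to a solution $u\in C(\R;L^2(\R^d))$ of \eqref{ZK} with $\|u(t)\|_{L^2}=\|u_0\|_{L^2}$. Moreover, the map $u_0\mapsto u$ is continuous from $L^2$ into $C([-T,T];L^2)$ for every $T>0$. This solution is a limit of smooth solutions in $C([-T,T];L^2)$, so it is a weak solution in our sense. By the preceding subsection it is the only one. This completes the proof of Theorem \ref{th1}. \qed

\section{Appendix}

\subsection{Proof of Lemma \ref{conv}}
Let $a(\xi)=\pa_{\xi_1}\om(\xi)=3\xi_1^2+|\xi'|^2$. Throughout the proof, $|\xi|\sim K$, $|\mu|\le2N$ and $\zeta=\xi+\mu$. If $m\ge0$ is measurable, the Cauchy--Schwarz inequality, first in $\mu$ and then in $\xi$, gives
\begin{equation}\label{CS}
\iint m(\xi,\mu)f_1(\xi)f_2(\xi+\mu)f_3(\mu)\,d\xi\,d\mu\le\sup_\xi\Big(\int m(\xi,\mu)^2\,d\mu\Big)^{1/2}.
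\end{equation}
Since $K\gg N$, we have $\pa_{\mu_1}\Omega=a(\zeta)-a(\mu)\gtrsim K^2$. Consequently,
\begin{equation}\label{thick}
\big|\{\mu_1:(\xi,\mu)\in\Sigma\}\big|\lesssim LK^{-2}\quad\text{for all fixed }\xi,\mu' .
\end{equation}
As $\mu'$ ranges over a set of measure $O(N^{d-1})$, \eqref{CS} with $m=1_\Sigma$ gives \eqref{conv1}.

We turn to \eqref{conv2}. Let $d=3$ and $L\ge N^3$. If $L\ge KN^2$, then \eqref{conv2} follows from \eqref{conv1}. We may thus assume that
$$\alpha:=\Big(\frac L{KN^2}\Big)^{1/2}<1 ,$$
and we have to prove the bound $\alpha^{1/2}N^2K^{-1}L^{1/2}$. The direction of the group velocity $\nabla\om$ is described by
$$V(\xi)=\frac{\nabla_{\xi'}\om(\xi)}{a(\xi)}=\xi_1G(\xi)\in\R^2,\qquad G(\xi)=\frac{2\xi'}{a(\xi)} .$$
We set $\rho=\alpha N/K$ and split $\Sigma=\Sigma_1\cup\Sigma_2$, where $|V(\zeta)-V(\xi)|\le\rho$ on $\Sigma_1$ and $|V(\zeta)-V(\xi)|>\rho$ on $\Sigma_2$.

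\smallskip
\noindent\emph{Contribution of $\Sigma_1$.}
We claim that on $\Sigma_1$,
\begin{equation}\label{mu1}
|\mu_1|\lesssim\alpha N+|\zeta_1|N/K .
\end{equation}
If $|\xi_1|>|\xi'|$, then $|\zeta_1|\sim K$ and \eqref{mu1} is trivial. Otherwise $|G(\xi)|\sim K^{-1}$. In this case \eqref{mu1} follows from the identity
$$\mu_1G(\xi)=\big(V(\zeta)-V(\xi)\big)-\zeta_1\big(G(\zeta)-G(\xi)\big)$$
and the bound $|G(\zeta)-G(\xi)|\lesssim NK^{-2}$.

Now fix $\xi$ and choose a unit vector $\nu\in\R^2$ orthogonal to $V(\xi)$. On $\Sigma_1$ we have $|\nu\cdot V(\zeta)|\le\rho$, and hence
$$|\zeta_1|\,|\nu\cdot\zeta'|\lesssim\rho K^2=\alpha NK .$$
Let $X\in2^\Z$ with $X\lesssim K$. If $|\zeta_1|\sim X$, then $\zeta'$ lies in the intersection of a disc of radius $2N$ with a strip of width $O(\alpha NK/X)$. This set has area $O(\alpha N^2K/X)$. Together with \eqref{thick} and \eqref{mu1}, this gives
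$$\int1_{\Sigma_1}\,\mu_1^2\,d\mu\lesssim\frac L{K^2}\Big(\alpha^2N^4+\sum_{X\lesssim K}\frac{X^2N^2}{K^2}\cdot\frac{\alpha N^2K}X\Big)\lesssim\frac{\alpha N^4L}{K^2}.$$
By \eqref{CS}, the contribution of $\Sigma_1$ is $O(\alpha^{1/2}N^2K^{-1}L^{1/2})$.

\smallskip
\noindent\emph{Contribution of $\Sigma_2$.}
Tile $\R^3$ by cubes $Q$ of side $N$. For $k\in\Z$ let
$$S_{Q,k}=\{\xi\in Q:kL\le\om(\xi)<(k+1)L\}.$$
Since $|\om(\mu)|\le8N^3\le8L$, we have $|\om(\zeta)-\om(\xi)-\lambda|\le9L$ on $\Sigma$. Hence, if $\xi$ lies in a given set $S_{Q,k}$, then $\zeta$ lies in one of $O(1)$ sets $S_{Q',k'}$, and conversely. By the Cauchy--Schwarz inequality in $(Q,k)$, it is enough to consider the case in which $f_1$ is supported in one set $S_{Q,k}$ and $f_2$ in one set $S_{Q',k'}$.

For fixed $\mu$, let
$$E_\mu=\big\{\xi\in S_{Q,k}:\ |\xi|\sim K,\ \xi+\mu\in S_{Q',k'},\ |V(\xi+\mu)-V(\xi)|>\rho\big\}.$$
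By the Cauchy--Schwarz inequality, first in $\xi$ and then in $\mu$, the contribution of $\Sigma_2$ is at most $2N\sup_\mu|E_\mu|^{1/2}$.

Write $V=(V_2,V_3)$. By symmetry it suffices to estimate the measure of the part of $E_\mu$ on which $|V_2(\xi+\mu)-V_2(\xi)|>\rho/2$. Fix $\xi_3$, which ranges over an interval of length $N$, and consider the map
$$(\xi_1,\xi_2)\mapsto\big(\om(\xi),\om(\xi+\mu)\big).$$
It sends the section of $E_\mu$ into a square of side $L$. On the part under consideration, the modulus of its Jacobian is
$$a(\xi)\,a(\xi+\mu)\,|V_2(\xi+\mu)-V_2(\xi)|\gtrsim K^4\rho .$$
Both components of the map are cubic polynomials. By B\'ezout's theorem, every point has at most nine preimages at which the Jacobian does not vanish. The area formula then yields
$$|E_\mu|\lesssim\frac{NL^2}{K^4\rho}=\frac{L^2}{\alpha K^3}.$$
Since $L^{1/2}=\alpha K^{1/2}N$, the contribution of $\Sigma_2$ is bounded by a constant times
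$$NL\,\alpha^{-1/2}K^{-3/2}=\alpha^{1/2}N^2K^{-1}L^{1/2}.$$
This proves \eqref{conv2}. \qed

\subsection{The exponent $b$ in dimension three}

\begin{lemm}\label{bclose}
Let $d=3$. If \eqref{BB} holds with $b'>b-1$, then $b<\frac12+\frac13(s+\frac12)$.
\end{lemm}

\begin{proof}
Let $\widehat f\ge0$ be smooth, nonzero and supported in a small ball centered at $\xi_*=(1,0,0)$. The space-time Fourier transform of $\pa_1(U(t)f)^2$ is nonzero and supported near $(2,2\xi_*)$, whereas $\om(2\xi_*)=8$. Hence there is a Schwartz function $\psi$, with $\widehat\psi$ compactly supported in $\{\xi\ne0,\ \tau\ne\om(\xi)\}$, such that
$$c_0:=\iint\pa_1\big(U(t)f\big)^2\,\psi\,dx\,dt\ne0 .$$
Take $\chi\in C_0^\infty(\R)$ with $\chi(0)=1$. For large $\lambda$, set
$$v_\lambda(t,x)=\chi(t)\,\big(U(\lambda^3t)f\big)(\lambda x),\qquad\psi_\lambda(t,x)=\psi(\lambda^3t,\lambda x).$$
Then $\|v_\lambda\|_{X^{s,b}}\sim\lambda^{s-3/2}$ and $\|\psi_\lambda\|_{X^{-s,-b'}}\sim\lambda^{-s-3b'-3}$. By dominated convergence,
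$$\iint\pa_1(v_\lambda^2)\,\psi_\lambda\,dx\,dt=\lambda^{-5}\big(c_0+o(1)\big).$$
Thus \eqref{BB} forces $-5\le s-3b'-6$. It follows that $b<b'+1\le\frac{s+2}3$, which is the claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BIT11} A. Babin, A. Ilyin and E. Titi, \emph{On the regularization mechanism for the periodic Korteweg--de Vries equation}, Comm. Pure Appl. Math. 64 (2011), 591--648.

\bibitem{BHT10} I. Bejenaru, S. Herr and D. Tataru, \emph{A convolution estimate for two-dimensional hypersurfaces}, Rev. Mat. Iberoam. 26 (2010), 707--728.

\bibitem{CKSTT08} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, \emph{Global well-posedness and scattering for the energy-critical nonlinear Schr\"odinger equation in $\R^3$}, Ann. of Math. 167 (2008), 767--865.

\bibitem{Fa95} A. V. Faminskii, \emph{The Cauchy problem for the Zakharov--Kuznetsov equation}, Differential Equations 31 (1995), 1002--1012.

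\bibitem{GH14} A. Gr\"unrock and S. Herr, \emph{The Fourier restriction norm method for the Zakharov--Kuznetsov equation}, Discrete Contin. Dyn. Syst. 34 (2014), 2061--2068.

\bibitem{HK23} S. Herr and S. Kinoshita, \emph{Subcritical well-posedness results for the Zakharov--Kuznetsov equation in dimension three and higher}, Ann. Inst. Fourier 73 (2023), 1203--1267.

\bibitem{IKT08} A. D. Ionescu, C. E. Kenig and D. Tataru, \emph{Global well-posedness of the KP-I initial-value problem in the energy space}, Invent. Math. 173 (2008), 265--304.

\bibitem{Kato95} T. Kato, \emph{On nonlinear Schr\"odinger equations. II. $H^s$-solutions and unconditional well-posedness}, J. Anal. Math. 67 (1995), 281--306.

\bibitem{Ki21} S. Kinoshita, \emph{Global well-posedness for the Cauchy problem of the Zakharov--Kuznetsov equation in 2D}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 38 (2021), 451--505.

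\bibitem{KT03} H. Koch and N. Tzvetkov, \emph{On the local well-posedness of the Benjamin--Ono equation in $H^s(\R)$}, Int. Math. Res. Not. (2003), 1449--1464.

\bibitem{LP09} F. Linares and A. Pastor, \emph{Well-posedness for the two-dimensional modified Zakharov--Kuznetsov equation}, SIAM J. Math. Anal. 41 (2009), 1323--1339.

\bibitem{LS09} F. Linares and J.-C. Saut, \emph{The Cauchy problem for the 3D Zakharov--Kuznetsov equation}, Discrete Contin. Dyn. Syst. 24 (2009), 547--565.

\bibitem{LZ} Y. Luo and J. Zheng, \emph{Unconditional uniqueness for the cubic nonlinear Schr\"odinger equation in $\dot H^{\frac12}(\R^3)$}, arXiv:2610.06501.

\bibitem{MP15} L. Molinet and D. Pilod, \emph{Bilinear Strichartz estimates for the Zakharov--Kuznetsov equation and applications}, Ann. Inst. H. Poincar\'e C Anal. Non Lin\'eaire 32 (2015), 347--371.

\bibitem{MT} L. Molinet and T. Tanaka, \emph{Improved bilinear Strichartz estimates with application to the well-posedness of periodic generalized KdV type equations}, arXiv preprint.

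\bibitem{MZ} L. Molinet and W. Zhu, \emph{$L^2(\R)$-unconditional well-posedness for low dispersion fractional KdV equations}, arXiv:2604.20405.

\bibitem{RV12} F. Ribaud and S. Vento, \emph{Well-posedness results for the three-dimensional Zakharov--Kuznetsov equation}, SIAM J. Math. Anal. 44 (2012), 2289--2304.

\bibitem{Tao06} T. Tao, \emph{Nonlinear dispersive equations: local and global analysis}, CBMS Regional Conference Series in Mathematics 106, Amer. Math. Soc., 2006.

\bibitem{ZK74} V. E. Zakharov and E. A. Kuznetsov, \emph{Three-dimensional solitons}, Sov. Phys. JETP 39 (1974), 285--286.

\bibitem{Zhou} Y. Zhou, \emph{Uniqueness of weak solution of the KdV equation}, Int. Math. Res. Not. (1997), 271--283.

\end{thebibliography}

\end{document}
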